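\documentclass{amsart}
\usepackage{amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm1}{Theorem 1}
\newtheorem*{thm2}{Theorem 2}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}

\title[]{A counterexample to the Pan--Rong conjecture in dimension 6}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an open $6$-manifold with nonnegative Ricci curvature and fundamental group $\Q$ whose universal cover has Euclidean volume growth. Thus the Pan--Rong conjecture, which is known in dimensions at most $5$, fails in all other dimensions.
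\end{abstract}

\maketitle

\section{Introduction}

The Milnor conjecture \cite{Mi} of 1968 asserts that $\pi_1(M)$ is finitely generated whenever $M$ is an open (complete and noncompact) $n$-manifold with $\Ric_M\ge0$. It holds for $n=2$ by Cohn-Vossen \cite{CV} and for $n=3$ by Liu \cite{Liu}, who built on Schoen--Yau \cite{SY}. Pan \cite{Pan1} gave a second proof for $n=3$ through tangent cones at infinity. The conjecture is false for $n\ge4$: Bru\`e--Naber--Semola \cite{BNS1,BNS2} found counterexamples in dimensions $7$ and $6$, and Wu--Yan \cite{WY} in dimensions $4$ and $5$.

The first case in Pan's proof is the one in which the universal cover $\widetilde M$ has Euclidean volume growth, that is, $\vol B_r(\tilde p)\ge cr^n$ for some $c>0$ and all $r$. Pan and Rong \cite{PR} conjectured that this hypothesis implies finite generation in every dimension. This is true if $M$ itself has Euclidean volume growth \cite{An,Li}, and under stability assumptions at infinity \cite{Pan2,PR}. Huang--Huang \cite{HH} proved the conjecture for $n=4$. Huang \cite{Hu} recently proved it for $n=5$ and left $n\ge6$ open. None of the counterexamples above satisfies the hypothesis. We settle all the remaining dimensions.

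\begin{thm1}
Let $n\ge6$ and let $\Gamma$ be any subgroup of $\Q$. There is an open $n$-manifold $M$ with $\Ric_M\ge0$ and $\pi_1(M)\cong\Gamma$ whose universal cover has Euclidean volume growth.
\end{thm1}

Together with the results just quoted, this shows that \emph{the Pan--Rong conjecture holds in dimension $n$ if and only if $n\le5$}. The universal covers in Theorem 1 split off a line. For $n\ge11$ we also obtain examples with $\Ric>0$ and $\pi_1\cong\Q/\Z$ (Example \ref{torsion}). It follows that the volume hypothesis excludes no abelian fundamental group at all (Corollary \ref{abelian}). All of this rests on the following construction.

\begin{thm2}
There is a complete simply connected $5$-manifold $X$ with $\Ric_X>0$ and Euclidean volume growth on which the discrete group $\Q/\Z$ acts properly by isometries.
\end{thm2}

The outline of the construction comes from \cite{BNS1}. One assembles several copies of a manifold with a cyclic action into a manifold with a larger cyclic action, untwists that action at infinity, and repeats. The difficulty is that the asymptotic volume ratio can only decrease, so the infinitely many operations must have summable cost. We split the untwisting into elementary moves, each of which acts on a $2$-torus of symmetries by $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. In a move the cross-section changes topology twice:
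$$S^4\longrightarrow \C P^2\#\overline{\C P}{}^2\longrightarrow S^4.$$
The middle manifold has a symmetry that normalizes the torus but does not exist on $S^4$. The key point is that each change of topology can be made near the singular line of a cone $\R\times C(S^3)$, where it costs arbitrarily little volume (Lemma \ref{two}).

Several tools are adapted from earlier work. Slow variation of cross-sections, and the shrinking of topology into the singular points of a suspension, are due to Colding--Naber \cite{CN}. The manifolds $K_i$ below are equivariant versions of the cores of Perelman \cite{Pe} and Burdick \cite{Bu}; we obtain them from the C-metric ansatz of general relativity \cite{PD}. We also use Ehrlich's conformal deformations \cite{Eh} and the shrinking of fibers as in Nash \cite{Na}.

\section{Proof of Theorem 1}

We first reduce Theorem 1 to Theorem 2. Let $q\in\Q$ act on $X\times\R$ by $q(x,s)=([q]x,s+q)$. This action is free. It is proper, since an element that moves a compact set to meet itself is bounded and lies in one of finitely many classes modulo $\Z$. The quotient by $\Q$ is noncompact because $\Q$ is not finitely generated. Hence $M=((X\times\R)/\Gamma)\times\R^{n-6}$ has the required properties.

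Until the last step, metrics are only locally $C^{1,1}$ and curvature bounds hold almost everywhere. Such metrics arise, in Fermi coordinates, when smooth manifolds are glued along boundaries whose metrics and second fundamental forms match. We say that metrics converge \emph{boundedly} if they converge in $C^1$ with bounded $C^{1,1}$ norms. In coordinates, $\Ric(g)$ is affine in $\partial^2g$, with coefficients smooth in $(g,\partial g)$. This has two standard consequences.
\begin{itemize}
\item[(A)] If several metrics converge boundedly to the same limit, then the Ricci tensor of a convex combination with fixed smooth weights is the same combination of their Ricci tensors, up to $o(1)$.
\item[(B)] Mollifying and averaging over a compact group approximate an invariant metric boundedly by smooth invariant ones, with a loss $o(1)$ in a lower Ricci bound.
\end{itemize}

We recall three formulas. In dimension $n$,
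\begin{equation}\label{conf}
\Ric(e^{-2u}g)=\Ric(g)+Lu+(n-2)(du^2-|du|^2g),
\end{equation}
where $Lu=(n-2)\nabla^2u+(\Delta u)g$. The Ricci tensor of $g_B+f^2g_N$, with $\dim N=d$, is the direct sum of
\begin{equation}\label{warp}
\Ric_B-d\,\nabla^2f/f\quad\text{and}\quad \Ric_N-\big(f\Delta f+(d-1)|\nabla f|^2\big)g_N.
\end{equation}
Finally, let $A$ be a $1$-form on $B$ and $\omega=dA$. By the Kaluza--Klein formulas, the Ricci tensors of $g_B+f^2(d\theta+A)^2$ and $g_B+f^2d\theta^2$ differ, in adapted orthonormal frames, by at most
\begin{equation}\label{KK}
C(n)\big(f^2|\omega|^2+f|\nabla\omega|+|\omega(\nabla f,\cdot)|\big).
\end{equation}

Let $(W,h)$ be a closed simply connected $4$-manifold with $\Ric_h\ge3$. Its cone is $e^{2s}(ds^2+h)$ on $\R\times W$. An end of a $5$-manifold $(Z,g)$ is \emph{conical with link $h$} if it is identified with $(s_0,\infty)\times W$ so that the translates of $e^{-2s}g$ converge boundedly to $ds^2+h$ on compact sets as $s\to+\infty$. A \emph{tip with link $h$} is defined in the same way, with $s\to-\infty$. A \emph{piece} is a simply connected $5$-manifold with $\Ric\ge0$ whose ends are one conical end and finitely many tips. The link of a piece means that of its conical end. When a group acts, all identifications are equivariant.

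The torus $T=(\R/2\pi\Z)^2$ acts on $S^4\subset\C^2\times\R$ by
$$(\theta,\phi)(w_1,w_2,t)=(e^{i\theta}w_1,e^{i\phi}w_2,t).$$
Put $\Z_m=\frac1m\Z/\Z$. An \emph{$(m,a,v)$-block} is a piece without tips, with an isometric $\Z_m$-action, whose link is a round $S^4$ of volume $v$ on which $q\in\Z_m$ acts as $(2\pi aq,2\pi q)\in T$. Only $a$ modulo $m$ matters. Theorem 2 will follow from three steps, in which $v$ is small and $v'<v$ is arbitrary.

\smallskip
\noindent\textit{Step 1. Pass from an $(m,0,v)$-block to a $(dm,m,v')$-block} (Lemma \ref{copy});\\
\textit{Step 2. Pass from an $(m,a,v)$-block to an $(m,a+1,v')$-block} (Lemma \ref{twist});\\
\textit{Step 3. Smooth the limit of infinitely many such operations} (Lemma \ref{smooth}).
\smallskip

We begin with two gluing lemmas. A \emph{path} is a family of invariant metrics that is continuous in $C^1$ and bounded in $C^{1,1}$. Write $h\sim_vh'$ if, up to scaling and equivariant isometry, $h$ and $h'$ are joined by a path with the following property: for some $v^+>v$, all its members have $\Ric\ge3$ when scaled to volume $v^+$. This relation is transitive and persists when $v$ decreases. A path of smooth metrics with $\Ric>0$, continuous in $C^2$, gives $h\sim_vh'$ for all small $v$.

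\begin{lem}\label{glue}
Let a finite group act isometrically on a piece $Z_0$ without tips, with link $h_0$, and on a piece $Z_1$, preserving a tip with link $h_1$. Put $v=\vol(h_1)$ and suppose that $\vol(h_0)>v$ and $h_0\sim_vh_1$. Then an arbitrarily small neighborhood of the tip can be replaced, equivariantly, so that the result is a piece containing a rescaled copy of any given compact subset of $Z_0$.
\end{lem}

\begin{proof}
Scale the path to have volume $v$, and call it $\hat h_\tau$, $\tau\in[0,1]$. Then $\hat h_1=h_1$ and $h_0=p_0^2\hat h_0$ with $p_0>1$. Fix $\delta\in(0,1)$ such that $\Ric(\hat h_\tau)\ge3(1+2\delta)^2$ and $(1-\delta)p_0>1+\delta$. By (B), and by mollifying in $\tau$, approximate this path by a smooth invariant path $h'_\tau$ of volume $v$. The approximation will be chosen as close as needed.

Fix a smooth convex function $u(s)$ such that $u=0$ for $s\le0$, $u''\ge40u'>0$ on $(0,2]$, and $u'$ equals a constant $\delta'\in(0,\delta)$ for $s\ge3$. On $(0,2]$ one can take a small multiple of $e^{Ks-1/s}$ with $K$ large. For $g=e^{2s}\bar g$, formula \eqref{conf} gives
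\begin{align*}
\Ric(e^{-2u}g)-\Ric(g)={}&u''(3ds^2+|ds|^2\bar g)+u'\big(3\nabla^2s+(\Delta s)\bar g\big)\\
&+3(2u'-u'^2)(|ds|^2\bar g-ds^2),
\end{align*}
with the right side computed in $\bar g$. If $\bar g$ is $C^1$-close to a product $ds^2+h$, the right side is at least $(\frac12u''-10|u'|)\bar g$, hence at least $\frac14u''\bar g$ on $[0,2]$.

Place $s=0$ far out in the end of $Z_0$ and multiply the metric by $e^{-2u}$. On $1\le s\le2$, use a cutoff function to pass from $\bar g$ to $ds^2+p_0^2h_0'$. Since $u''>0$ there, (A) shows that the Ricci curvature stays nonnegative. For a fixed $h$, the metric $e^{2\psi(s)}(ds^2+h)$ has radial and tangential Ricci tensors
\begin{equation}\label{cyl}
-4\psi''\,ds^2\quad\text{and}\quad \Ric_h-(\psi''+3\psi'^2)h.
\end{equation}
So $\Ric\ge0$ also for $s\ge2$, where $\psi'\le1-u'(2)<1$. The end of $Z_0$ is now exactly the cone over $((1-\delta')p_0)^2h_0'$.

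The same argument with $u(-s)$, deep inside the tip of $Z_1$, makes the tip exactly the cone over $(1+\delta')^2h_1'$. Here $\psi'\le1+\delta'$, and we use $\Ric(h_1')>3(1+\delta)^2$ in \eqref{cyl}.

It remains to join these two cones. Up to scale, the cone over $p^2h$ is $e^{2ps}(ds^2+h)$. Keeping $h_0'$ fixed, first decrease $\psi'$ from $(1-\delta')p_0$ to $1+\delta$. By \eqref{cyl} this keeps $\Ric\ge0$. By Moser's argument, after an equivariant isotopy we may assume that all $h'_\tau$ have the same volume form. Now use
$$e^{2\psi(s)}\big(ds^2+h'_{\tau(s/N)}\big),\qquad \psi'(s)=p(s/N).$$
Here $\tau$ goes from $0$ to $1$, $p$ decreases from $1+\delta$ to $1+\delta'$, both are constant outside a compact interval, and $p'<0$ on the support of $\tau'$. Off that support, \eqref{cyl} applies. On it, in a frame orthonormal for $ds^2+h'_\tau$, the radial Ricci curvature is $-4p'/N+O(N^{-2})$; this uses the constancy of the volume form. The mixed terms are $O(N^{-1})$, and the tangential part is $\Ric(h'_\tau)-3p^2h_\tau'+O(N^{-1})$. For large $N$ this tensor is positive definite. The glued manifold is simply connected by van Kampen's theorem.
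\end{proof}

We always rescale the result so that the copy of the compact subset of $Z_0$ is isometric to the original. Taking $Z_1$ to be a cone, we see that the link $h_0$ of $Z_0$ can be \emph{changed} to any $h_1$ that satisfies the hypotheses.

\begin{lem}\label{fill}
Let $Y$ be a smooth compact Riemannian manifold with $\Ric>0$ and totally geodesic boundary $(W,h)$, where $\Ric_h>0$. For all small $\mu>0$, the interior of $Y$ has a complete metric with $\Ric\ge0$ that is the cone over $\mu^2h$ outside a compact set. It has $\Ric\ge c>0$ on some open set, and it is invariant under the isometries of $Y$.
\end{lem}

\begin{proof}
Take an invariant function $u$ that vanishes on $W$ and has outward normal derivative $1$. For small $\mu$ the metric $e^{2\mu u}g_Y$ has $\Ric>0$, and its boundary has second fundamental form $\mu h$. Attach the part $r\ge1/\mu$ of the cone $dr^2+\mu^2r^2h$.
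\end{proof}

We can now carry out Step 1.

\begin{lem}\label{copy}
Let $d\ge2$ and $0<v'<v$, and let $U$ be a relatively compact invariant open subset of an $(m,0,v)$-block. There is a $(dm,m,v')$-block that contains $U$ isometrically and $\Z_m$-equivariantly, such that $qU\cap U=\emptyset$ for $q\in\Z_{dm}\setminus\Z_m$.
\end{lem}

\begin{proof}
Write points of $\R^5$ as $x=(w_1,\xi)$, with $\xi=(w_2,t)\in\R^3$. Let $q\in\Z_{dm}$ act as $(2\pi mq,2\pi q)$. The points $x_j=(e^{2\pi ij/d},0)$ form one orbit. Their stabilizer is $\Z_m$, which acts as $(0,2\pi q)$.

Choose an invariant function $\lambda$, smooth and positive away from the $x_j$, that equals $|x-x_j|$ near $x_j$ and $|x|$ outside a compact set. Choose $A>0$ with $v'<\vol(S^4(1))/(1+A^2)<v$, and put
$$\Psi=\sqrt{A^2|\xi|^2+\epsilon^2\lambda^2}+C\epsilon\sqrt{1+|x|^2}.$$
Since the Euclidean norm is convex, the Hessian of the first term is at least $\kappa\epsilon\nabla^2\lambda$ for a function $\kappa$ with values in $[0,1]$. Moreover $\nabla^2\lambda\ge0$ outside a compact subset of $\R^5\setminus\{x_j\}$. Thus $\nabla^2\Psi\ge0$ for a constant $C$ independent of $\epsilon$. The graph of $\Psi$ over $\R^5\setminus\{x_j\}$ therefore has nonnegative sectional curvature, and it is a piece with $d$ tips.

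Each of its tangent cones, at the tips and at infinity, is the graph of a function $\Theta+\ell$. At $x_j$ we have $\Theta=\sqrt{A^2|\xi|^2+\epsilon^2|x|^2}$, and $\ell$ is a linear function of $w_1$ of size $O(\epsilon)$. At infinity, $\Theta=\sqrt{A^2|\xi|^2+\epsilon^2|x|^2}+C\epsilon|x|$ and $\ell=0$. As $\epsilon\to0$, the volumes of all the links tend to that of the link of the graph of $A|\xi|$, which is $\vol(S^4(1))/(1+A^2)$. Fix $\epsilon$ so that they all lie in $(v',v)$.

For $\tau\in[0,1]$, let $h_\tau$ be the link of the graph of $\tau\Theta+\ell$. Then $h_0$ is an equator of $S^5$. For $\tau>0$, $h_\tau$ is a strictly convex hypersurface of $S^5$, so $\Ric(h_\tau)>3$. The convex regions bounded by these hypersurfaces shrink as $\tau$ grows. By Crofton's formula, $\vol(h_\tau)\ge\vol(h_1)$. By compactness, $h_0\sim_{\vol(h_1)}h_1$.

Use Lemma \ref{glue} to insert the given block at one tip, and transport it to the other tips by the group. Then change the link at infinity to the round sphere of volume $v'$.
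\end{proof}

Step 2 needs some $T$-invariant metrics on $4$-manifolds. We obtain them by shrinking circles. Fix a smooth concave function $\Phi$ on $[0,\infty)$ with $\Phi(z)=z$ for $z\le\frac12$ and $\Phi(z)=1$ for $z\ge2$.

\begin{lem}\label{shrink}
Let $g_B+f^2d\theta^2$ have $\Ric\ge c>0$, and let $\sigma>0$ be a function on $B$. Assume $|\nabla^2f|\le Cf$ and $|\nabla^2\sigma|\le C\sigma$. For constants $\kappa,\beta>0$ and $\eta\in(0,1)$, put
$$f_\beta=\beta f^{1-\eta}\sigma^\eta,\qquad \tilde f=f_\beta\,\Phi(\kappa f/f_\beta).$$
If $\eta\le\eta_0(c,C,\dim B)$, then $g_B+\tilde f^2d\theta^2$ has $\Ric\ge c/2$ for all $\kappa$ and $\beta$. Moreover, $d\log\tilde f$ is a convex combination of $d\log f$ and $d\log\sigma$.
\end{lem}

\begin{proof}
The function $(y,z)\mapsto z\Phi(y/z)$ is concave, homogeneous of degree one, and nondecreasing in each variable. Hence $\tilde f=H(f,\sigma)$, where $H$ is concave and homogeneous of degree one, and $e=\sigma H_\sigma/H$ lies in $[0,\eta]$. It follows that
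$$\frac{d\tilde f}{\tilde f}=(1-e)\frac{df}{f}+e\frac{d\sigma}{\sigma},\qquad
\frac{\nabla^2\tilde f}{\tilde f}\le(1-e)\frac{\nabla^2f}{f}+e\frac{\nabla^2\sigma}{\sigma}.$$
Now apply \eqref{warp}.
\end{proof}

Note that $\tilde f\le f_\beta$. Also $\tilde f=\kappa f$ where $\kappa(f/\sigma)^\eta\le\beta/2$, in particular near $\{f=0\}$, and $\tilde f=f_\beta$ where $\kappa(f/\sigma)^\eta\ge2\beta$.

Let $F$ be the quotient of $[0,1]^2\times T$, with coordinates $(x,y,\theta,\phi)$, in which we collapse the circles generated by $\partial_\theta$ over $y=0,1$, by $\partial_\phi$ over $x=0$, and by $\partial_\phi-\partial_\theta$ over $x=1$. This is the $S^2$-bundle over $S^2$ associated with the Hopf bundle, so $F\cong\C P^2\#\overline{\C P}{}^2$. The map
$$J(x,y,\theta,\phi)=(1-x,y,\theta+\phi,-\phi)$$
is a diffeomorphism of $F$. It conjugates the action of $(\theta,\phi)\in T$ to that of $(\theta+\phi,-\phi)$.

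\begin{lem}\label{core}
There are a $T$-invariant metric $g_\Sigma$ on $\Sigma=S^3$ with $\Ric\ge1$, and compact simply connected Riemannian $T$-manifolds $K_0,K_1$ with boundary $\Sigma$, with the following properties. Let $W_{ij}$ be obtained by attaching $K_i$ and $K_j$ to the two ends of the band
$$\big([\pi/6,5\pi/6]\times\Sigma,\ d\rho^2+\sin^2\!\rho\;g_\Sigma\big).$$
\begin{enumerate}
\item $W_{00}$ is smooth, and is joined to the round $S^4$ through smooth $T$-invariant metrics with $\Ric>0$.
\item $W_{01}\cong W_{10}$ is smooth, and is joined in the same way to a $J$-invariant metric $h_F$ on $F$.
\item A multiple of $h_F$ is the link of a $T$-invariant piece $Q$ without tips.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{An explicit family.} Regard $(x,\phi)$ and $(y,\theta)$ as height and angle coordinates on the two factors of $S^2\times S^2$. For $t\in[0,1)$ put $P(x)=x(1-x)(1+tx)$, $\Omega=1-t+t(x+y)$, and
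$$g_t=\frac{1-t}{\Omega^2}\left(\frac{dx^2}{P(x)}+4P(x)d\phi^2+\frac{dy^2}{P(y)}+4P(y)d\theta^2\right).$$
The metric $g_0$ is a product of unit spheres. In general $g_t$ is smooth except along $x=1$ and $y=1$. It becomes smooth there if $d\phi$, respectively $d\theta$, is divided by $1+t$.

The surface $dx^2/P+4Pd\phi^2$ has curvature $-P''/2$. On it, $|dx|^2=P$ and $\nabla^2x$ is $P'/2$ times the metric. By \eqref{conf}, the $(x,\phi)$-plane is an eigenspace of $\Ric(g_t)$ with eigenvalue
\begin{align*}
&\frac{-\frac12P''(x)\Omega^2+t\Omega\big(2P'(x)+P'(y)\big)-3t^2\big(P(x)+P(y)\big)}{1-t}\\
&\qquad=1+t+t^2+t(1-t)x+t^2(2xy-y^2)\ \ge\ 1.
\end{align*}
By symmetry, $\Ric(g_t)\ge1$.

Introduce $w\in\C^2$ by $y=(1-t)|w_1|^2$, $x=(1-t)|w_2|^2$, $\arg w_1=\theta$ and $\arg w_2=\phi$. As $t\to1$, $g_t$ converges smoothly on compact sets to the unit round metric $4|dw|^2/(1+|w|^2)^2$. Fix $t_1$ close to $1$, with $25(1-t_1)<\frac13$. Using an invariant cutoff supported in $|w|<5$, deform $g_{t_1}$ linearly until it is exactly round on $|w|\le4$. This keeps $\Ric>0$. Together with $g_t$, $0\le t\le t_1$, we get a compact family of metrics of the form
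$$\text{(a metric in $x,y$)}+f_1^2d\theta^2+f_2^2d\phi^2.$$
It starts at $g_0$. Its last member contains the part $\rho\le5\pi/6$ of the unit sphere $S^4$, where $\rho=2\arctan|w|$.

\emph{Shrinking the circles.} Choose a smooth positive function $\sigma$ of $\rho$ on $S^4$, symmetric under $\rho\mapsto\pi-\rho$ and equal to $\sin\rho$ on $[\pi/6,5\pi/6]$. Extend it from $\{\rho\le5\pi/6\}$ to a smooth positive invariant function on $S^2\times S^2$. Along the family, interpolate linearly from the constant $1$ to this function, and call the result $\sigma$ again.

Apply Lemma \ref{shrink} to $f_2$, with $\kappa=1$ on $x<\frac12$ and $\kappa=1/(1+t)$ on $x>\frac12$. For small $\beta$ the two definitions agree near $x=\frac12$. The hypotheses hold uniformly in the family: $\nabla^2f_2/f_2$ is part of the curvature tensor, and the metrics are smooth after rescaling the angles locally. Then treat $f_1$ in the same way, with $y$ in place of $x$ and with new constants $\eta,\beta$. The resulting metrics are smooth on $S^2\times S^2$. Their Ricci curvature has a positive lower bound independent of the second $\beta$, which we may still decrease.

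Perform the same two operations on the round $S^4$, with $\kappa=1$ and with the same constants, chosen small enough for both purposes. Increasing the second $\beta$ and then the first undoes them while keeping $\Ric>0$. On $\pi/6\le\rho\le5\pi/6$, each of $f_1,f_2,\sigma$ is $\sin\rho$ times a function on $S^3$. By homogeneity, the new metric there is $d\rho^2+\sin^2\!\rho\,g_\Sigma$ for some $g_\Sigma$. Formula \eqref{warp} at $\rho=\pi/6$ gives $\Ric_\Sigma>5/4$. Taking $K_0=\{\rho\le\pi/6\}$ proves (1).

\emph{Twisting.} Fix a smooth function $\alpha(x)$ that vanishes on $[0,\frac13]$ and satisfies $\alpha(1-x)=1-\alpha(x)$. Replace $d\theta$ by $d\theta+\alpha\,d\phi$ throughout the family on $S^2\times S^2$. This gives smooth $T$-invariant metrics on $F$.

The form $\omega=\alpha'dx\wedge d\phi$ is supported in $\frac13\le x\le\frac23$. There the base metric is diagonal and independent of the second $\beta$, and $|\omega|$, $|\nabla\omega|$, $\partial_x\log f_1$ and $\partial_x\log\sigma$ are bounded. By Lemma \ref{shrink}, $|\omega(\nabla\tilde f_1,\cdot)|\le C\tilde f_1$. The error \eqref{KK} is therefore $O(\max\tilde f_1)=O(\beta)$, and $\Ric>0$ along the whole family if $\beta$ is small. The region $\rho\le5\pi/6$ of the last member lies in $x<\frac13$ and is unaffected. So the last member is $W_{01}$, where $K_1$ is the complement of the ball $\rho<5\pi/6$.

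Before twisting, the first member is a product of two positively curved surfaces of revolution, and the base surface is symmetric under $x\mapsto1-x$. Scale the fiber surface by a factor decreasing from $1$ to a small $\lambda$. This only improves the preceding estimate, and now $\omega(\nabla\tilde f_1,\cdot)=0$. If $\lambda$ is small, \eqref{KK} also lets us deform the fiber, through positively curved surfaces of revolution, to the round sphere of radius $\lambda$. Call the resulting metric $h_F$. Since $J$ preserves $d\theta+\alpha\,d\phi$, it is an isometry of $h_F$. This proves (2).

Finally, replace the fiber by the hemisphere $S^3_+$ of radius $\lambda$ that it bounds, keeping the base and the connection. For small $\lambda$, \eqref{KK} shows that this disc bundle over $S^2$ has $\Ric>0$. Its boundary $(F,h_F)$ is totally geodesic. Lemma \ref{fill} gives (3).
\end{proof}

The next lemma changes the topology of a link with an arbitrarily small loss of volume.

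\begin{lem}\label{two}
There is $v_*>0$ with the following property. Let $(i,j,l)$ be $(0,0,1)$ or $(0,1,0)$, and let $0<v'<v\le v_*$. Then there is a $T$-invariant piece with link $h_\infty$ and with two tips, whose links $h_\pm$ have volumes $v_\pm<v$, such that $\vol(h_\infty)>v'$ and
$$h_-\sim_{v_-}W_{ij},\qquad h_+\sim_{v_+}W_{jl},\qquad h_\infty\sim_{v'}W_{il}.$$
\end{lem}

\begin{proof}
Choose $\nu$ so that $V=\frac43\nu^3\vol(\Sigma)$ lies in $(v',v)$. For small $v_*$ we have $\nu\le\frac18$. Let $K_i^\nu$ be the union of $K_i$ with the part $\pi/6\le\rho\le\arccos\nu$ of the band, scaled by $(1-\nu^2)^{-1/2}$. Its boundary is $(\Sigma,g_\Sigma)$, with second fundamental form $\nu g_\Sigma$. Its Ricci curvature and its volume are at least some $c_0\in(0,1)$ independent of $\nu$. Fix $\epsilon_0\le\frac18$ with $4\epsilon_0^2\le c_0$.

\emph{The links.} A \emph{profile} is a smooth positive function $k$ on an interval $[0,L]$ with $k(0)=k(L)$ and $k'(0)=-k'(L)=\nu$. Let $W_{ij}(k)$ be $d\vartheta^2+k(\vartheta)^2g_\Sigma$, capped by $K_i^\nu$ and $K_j^\nu$ scaled by $k(0)$. This metric is $C^{1,1}$. A smooth family of profiles gives a path on a fixed manifold, once the interval is parametrized with speed $k(0)$ near its ends. Between the caps, the Ricci curvature is $-3k''/k$ in the $\vartheta$-direction and at least $-k''/k+(1-2k'^2)/k^2$ along $\Sigma$. Hence $\Ric\ge3$ whenever $k''+k\le0$, $k\le\frac13$ and $k(0)\le\epsilon_0$.

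For $e>0$ and $\delta\ge0$, consider the profile
$$k_{e,\delta}=\nu\sin\vartheta+(e+\delta)\cos\vartheta-\delta,\qquad 0\le\vartheta\le2\arctan\frac{\nu}{e+\delta}.$$
It satisfies $k''+k=-\delta$ and $k(0)=e$. Substituting $p=k'$ gives
$$\int k^3\,d\vartheta=\int_{-\nu}^{\nu}\frac{k^3}{k+\delta}\,dp,\qquad k=\sqrt{\nu^2-p^2+(e+\delta)^2}-\delta.$$
So the volume of $W_{ij}(k_{e,\delta})$ is strictly increasing in $e$ and strictly decreasing in $\delta$, and it tends to $V$ as $e,\delta\to0$.

Let $\epsilon<\epsilon_0$ be small and put $k=k_{\epsilon,\epsilon}$. Move $(e,\delta)$ linearly from $(\epsilon,\epsilon)$ to $(\epsilon,0)$, and then to $(\sqrt{1-\nu^2},0)$. This path joins $W_{ij}(k)$ to $W_{ij}$. While $e\le\epsilon_0$, we have $\Ric\ge3+\delta$ and the volume strictly increases. While $e\ge\epsilon_0$, we have $\Ric\ge c_0$ and the volume is at least $c_0\epsilon_0^4$. Therefore, if $v_*$ is small,
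\begin{equation}\label{link}
W_{ij}(k)\sim_{\vol W_{ij}(k)}W_{ij}.
\end{equation}
The same holds for the pairs $jl$ and $il$, and for small $\epsilon$ all three volumes lie in $(v',v)$.

\emph{The piece.} Let $L=2\arctan(\nu/2\epsilon)$; we may assume $L>3\pi/4$. In the upper half of the $(x,y)$-plane, let $D$ be the convex region bounded by the segment joining $p_\pm=(\pm1,0)$ and by two rays from $p_\pm$, with both interior angles equal to $L$. Let $r_\pm$ be the distance to $p_\pm$, and put
$$b_\pm=\nu y+2\epsilon(1\mp x)-\epsilon r_\pm,\qquad z=\frac{b_--b_+}{2\epsilon}=2x-\frac{r_--r_+}{2}.$$
The functions $b_\pm$ are concave. In polar coordinates at $p_\pm$, with the angle measured from the segment, $b_\pm=r_\pm k(\vartheta)$. Since $|r_--r_+|\le2|x|$, the function $z$ has the sign of $x$, and $|z|\ge|x|$.

Choose a smooth even convex function $\mu$ with $\mu(s)=|s|$ for $|s|\ge\frac12$, and a smooth even probability density $\chi$ supported in $[-1,1]$. Define
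$$b=\frac{b_-+b_+}{2}-\epsilon\int\mu(z+sy)\chi(s)\,ds.$$
As a function of $(b_-,b_+,y)$, this is concave and nondecreasing in $b_\pm$, because $|\mu'|\le1$. Hence $b$ is concave on $D$, and $|\nabla b|\le\nu+4\epsilon\le\frac58$. Where $|x|\ge\frac12+y$, we have $b=\min(b_-,b_+)$. This region contains a neighborhood of $p_\pm$ and of both rays, so $b$ is smooth away from $p_\pm$.

On the rays $b=\epsilon r_\pm$, and on the segment $b=\epsilon(1-\mu(x))$. Thus along each of the three open edges, $b$ is positive and concave, with slope at most $\epsilon$ in absolute value. Its inward normal derivative is $\nu$ on all three; on the segment this uses that $\chi$ is even. By concavity, $b>0$ on $D\setminus\{p_\pm\}$.

Give $(D\setminus\{p_\pm\})\times\Sigma$ the metric $dx^2+dy^2+b^2g_\Sigma$. Along each open edge $E$, with arclength $s$, attach $E\times K$ with the metric $ds^2+b^2g_K$. Take $K=K_i^\nu$ on the left ray, $K_j^\nu$ on the segment, and $K_l^\nu$ on the right ray. By \eqref{warp} all four parts have $\Ric\ge0$, since $2|\nabla b|^2\le1$ and $3\epsilon^2\le c_0$. Along each interface the metrics agree. So do the second fundamental forms, which vanish on $\partial_s$ and have principal curvature $\nu/b$ along $\Sigma$. We obtain a simply connected $C^{1,1}$ manifold with $\Ric\ge0$. Near $p_-$ and $p_+$ it is exactly the cone over $h_-=W_{ij}(k)$ and over $h_+=W_{jl}(k)$, respectively.

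\emph{The end.} As $R\to\infty$, the functions $R^{-1}b(Rx,Ry)$ converge smoothly on $y>0$ to the concave homogeneous function
$$b_\infty=\nu y-\epsilon\sqrt{x^2+y^2}-\epsilon\int|2x+sy|\chi(s)\,ds.$$
Near each ray our manifold is exactly part of a cone with vertex $p_\pm$. Interpolating between the two translations that move $p_\pm$ to the origin, we see that the end is conical. Its link is $h_\infty=W_{il}(k_\infty)$, where $k_\infty(\vartheta)=b_\infty(\cos\vartheta,\sin\vartheta)$ on $[\pi-L,L]$. Up to a shift of the interval this is a profile with end values $\epsilon$, and concavity gives $k_\infty''+k_\infty\le0$.

Scale $W_{il}(k_\infty)$ and $W_{il}(k)$ so that both profiles are defined on $[0,\pi]$, and interpolate the profiles linearly. As $\epsilon\to0$, all these profiles converge uniformly to $\nu\sin\vartheta$, and each such profile $\hat k$ satisfies $\hat k''+(1-o(1))\hat k\le0$. Along this path, therefore, $\Ric\ge3-o(1)$ and the volume is $V+o(1)$. Since $V>v'$, for small $\epsilon$ we get $\vol(h_\infty)>v'$ and $h_\infty\sim_{v'}W_{il}(k)$. Now \eqref{link} completes the proof.
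\end{proof}

Decrease $v_*$ so that $W_{00}\sim_{v_*}S^4$, $W_{01}\sim_{v_*}h_F$, and the link of $Q$ has volume greater than $v_*$.

\begin{lem}\label{twist}
Let $0<v'<v\le v_*$. Every relatively compact invariant open subset of an $(m,a,v)$-block embeds isometrically and equivariantly in an $(m,a+1,v')$-block.
\end{lem}

\begin{proof}
Fix $v''\in(v',v)$. Take the piece of Lemma \ref{two} for $(0,0,1)$ and the volumes $v''<v$. Let $q\in\Z_m$ act on it, and on $Q$, as $(2\pi aq,2\pi q)$. By Lemma \ref{glue}, insert the given block at the first tip and $Q$ at the second. Then change the link at infinity to the multiple of $h_F$ of volume $v''$.

Identify this link with $F$ anew by composing with the isometry $J$. Now $q$ acts on it as $(2\pi(a+1)q,-2\pi q)$. Let $\Z_m$ act by this formula on a second copy of $Q$, and on the piece of Lemma \ref{two} for $(0,1,0)$ and the volumes $v'<v''$. Insert the manifold just constructed at the first tip and $Q$ at the second. Then change the link at infinity to the round $S^4$ of volume $v'$. Finally, compose the identification of this link with $w_2\mapsto\bar w_2$. Then $q$ acts as $(2\pi(a+1)q,2\pi q)$.
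\end{proof}

For Step 3 we spread positive curvature over the manifold and then mollify.

\begin{lem}\label{smooth}
Let a discrete group $\Lambda$ act properly, smoothly and isometrically on a connected manifold of dimension $n\ge3$ with a locally $C^{1,1}$ metric $g$. Suppose that $\Ric\ge0$, and that $\Ric\ge c>0$ on a nonempty open set $O$. Then there is a smooth invariant metric $g'$ with $\Ric>0$ and $\frac12g\le g'\le2g$.
\end{lem}

\begin{proof}
Cover the manifold by the interiors of countably many smoothly embedded closed balls $B_j$ whose centers lie in $O$. In ball coordinates put $\psi=1-|x|^2$, and let $u_j=e^{-A/\psi}$, extended by zero. On $B_j\setminus O$, $|d\psi|$ is bounded below, and for $A\ge2$,
$$Lu_j\ge u_j\Big[\Big(\frac{A^2}{\psi^4}-\frac{2A}{\psi^3}\Big)|d\psi|^2-\frac{C_jA}{\psi^2}\Big]g.$$
For large $A=A_j$ this gives $Lu_j\ge|du_j|g$ outside $O$. Also $du_j\ne0$ in $\operatorname{int}B_j\setminus O$.

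By properness, $\sum_{\gamma\in\Lambda}u_j\circ\gamma$ is a locally finite sum of bounded multiplicity. Put
$$u=\sum_j\epsilon_j\sum_{\gamma}u_j\circ\gamma,\qquad S=\sum_j\epsilon_j\sum_\gamma|d(u_j\circ\gamma)|.$$
Choose $\epsilon_j>0$ so small that $u$ is smooth, $S$ is continuous, and $|u|$, $S$ and $|\nabla^2u|$ are uniformly small. On $\Lambda O$, the metric $e^{-2u}g$ still has uniformly positive Ricci curvature. Off $\Lambda O$ we have $S>0$ and $|du|\le S$, so \eqref{conf} gives
$$\Ric(e^{-2u}g)\ge\big(S-(n-2)S^2\big)g\ge\tfrac12Sg.$$
The Ricci curvature is now locally uniformly positive. Mollify in a locally finite invariant family of charts, with small enough radii, and patch the results with an invariant partition of unity. By (A) and (B) this gives $g'$.
\end{proof}

\begin{proof}[Proof of Theorem 2]
Lemma \ref{fill}, applied to a $5$-dimensional hemisphere, gives a $(1,0,v_1)$-block $X_1$ with $v_1\le v_*$. Fix $p\in X_1$ near which $\Ric\ge c>0$, and fix numbers $v_1>v_2>\dots>v_1/2$. We construct $(j!,0,v_j)$-blocks $X_j$ by induction.

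In $X_j$ we have $R^{-5}\vol B_R(p)\to v_j/5$. Choose $R_j\ge j$ with
$$\vol B_{R_j}(p)\ge v_1R_j^5/10.$$
By truncating the conical end, choose a relatively compact, simply connected, invariant open set $U_j\subset X_j$ that contains $B_{R_j+1}(p)$ and, if $j>1$, the closure of $U_{j-1}$. Apply Lemma \ref{copy} with $d=j+1$. Then apply Lemma \ref{twist} exactly $(j+1)!-j!$ times, letting the volumes decrease to $v_{j+1}$. The result is a $((j+1)!,0,v_{j+1})$-block $X_{j+1}\supset U_j$. In it, every element of $\Z_{(j+1)!}\setminus\Z_{j!}$ moves $U_j$ off itself.

The union $X=\bigcup_jU_j$ is simply connected and has $\Ric\ge0$. It is complete, because its balls $B_{R_j}(p)$ agree with those of $X_j$. The group $\Q/\Z=\bigcup_j\Z_{j!}$ acts on it isometrically. If $qU_j$ meets $U_j$, then $qU_l$ meets $U_l$ for all $l\ge j$, which forces $q\in\Z_{j!}$. So the action is proper.

Now apply Lemma \ref{smooth}. The new metric is bi-Lipschitz to the old one, so it is complete and $\limsup_{R\to\infty}R^{-5}\vol B_R(p)>0$. By the Bishop--Gromov inequality, it has Euclidean volume growth. This proves Theorem 2, and with it Theorem 1.
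\end{proof}

\begin{exmp}\label{torsion}
For $n\ge11$, every subgroup $\Lambda$ of $\Q/\Z$ is the fundamental group of an open $n$-manifold with $\Ric>0$ whose universal cover has Euclidean volume growth. Indeed, apply Lemma \ref{fill} to $S^{n-8}_+\times S^3$. This gives a simply connected $(n-5)$-manifold $N$ with $\Ric\ge0$ and Euclidean volume growth, on which $\Q/\Z\subset S^1$ acts freely by the Hopf action. The diagonal action of $\Lambda$ on $X\times N$ is free and proper. Apply Lemma \ref{smooth} and take the quotient. We do not know whether $\Ric>0$, or an infinite torsion group, can be achieved in dimension $6$ under the volume hypothesis.
\end{exmp}

\begin{cor}\label{abelian}
For an abelian group $\Gamma$, the following are equivalent.
\begin{enumerate}
\item $\Gamma$ is the fundamental group of an open manifold with $\Ric\ge0$.
\item $\Gamma$ is the fundamental group of such a manifold whose universal cover has Euclidean volume growth.
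\item $\Gamma$ embeds in $\Q^r\oplus(\Q/\Z)^r$ for some $r$.
\end{enumerate}
\end{cor}

\begin{proof}
Products of the manifolds in Theorem 1 and Example \ref{torsion}, and their covers, show that (3) implies (2). Clearly (2) implies (1).

Kapovitch--Wilking \cite{KW} proved that if the fundamental group of a complete $n$-manifold with $\Ric\ge0$ is finitely generated, then it is generated by at most $C(n)$ elements. Assume (1) and apply this to covers. Then the torsion-free rank of $\Gamma$ and all its $p$-ranks are at most $C(n)$. So the divisible hull of $\Gamma$ embeds in $\Q^r\oplus(\Q/\Z)^r$ with $r=C(n)$.
\end{proof}

\end{document}
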